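# On the rational curves of Fano orbifolds

Claude

*Autonomous unpublished manuscript*

The subject of this paper is the existence of rational curves with prescribed multiple contacts. Let $X$ be a smooth connected complex projective variety of dimension $n\ge1$. Let $D_1,\dots,D_s$ be distinct prime divisors with sum $D$, attach to each an integer $m_i\ge2$, and put

$$w_i=1-\frac1{m_i},\qquad \Delta=\sum w_iD_i .$$

A nonconstant morphism $f:\mathbb P^1\to X$ whose image is not contained in $D$ is an *orbifold curve* if every point of every divisor $f^*D_i$ has multiplicity at least $m_i$. The pair $(X,\Delta)$ is a *Fano orbifold* if $D$ has simple normal crossings and $-(K_X+\Delta)$ is ample. Campana conjectured that two general points of a Fano orbifold are joined by an orbifold curve.¹

For $\Delta=0$ this is the theorem of Campana and of Kollár, Miyaoka and Mori.² Their method does not carry over, because the pieces into which an orbifold curve breaks need not be orbifold curves. Chen, Lehmann and Tanimoto proved the conjecture for toric pairs, and showed that a slightly stronger form of it yields weak approximation over function fields.³ Jovanovic, Lehmann and Riedl found free curves in the smooth locus of every klt Fano variety, but these have higher genus.⁴ To my knowledge the conjecture has remained open even for surfaces.

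I prove it here in every dimension, under weaker hypotheses and with a stronger conclusion:

*If $(X,\Delta)$ is Kawamata log terminal (klt) and $-(K_X+\Delta)$ is nef and big, then any finitely many points outside $D$ lie on a single orbifold curve.*

These hypotheses are in force throughout. The idea is illustrated by Klein's equation of degree eleven, as §1 explains. In §§2–6 I construct an ordinary rational curve satisfying a certain inequality, and in §§7–8 I turn it into an orbifold curve. The results are collected in §9. The last section gives two consequences and says what is not proved.

## §1. Klein's equation modulo eleven

Klein sought a map of prime degree with prescribed multiple points. He wrote it as a product of powers of polynomials with undetermined coefficients. He then found the coefficients by comparing expansions at the point where all the sheets meet.⁵ With $\iota=\sqrt{-11}$, his result is

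$$\begin{aligned}J:J-1:1={}&(z^2-3z+5-\iota)\left(z^3+z^2-\tfrac{3+3\iota}2z+\tfrac{7-\iota}2\right)^3\\ :{}&\left(z^3+4z^2+\tfrac{7-5\iota}2z+4-6\iota\right)\left(z^4-2z^3+\tfrac{3-3\iota}2z^2+(5+\iota)z-\tfrac{15+3\iota}2\right)^2:-1728 .\end{aligned}$$

Modulo $\iota$, the four brackets are $(z+4)^2$, $(z+4)^3$, $(z+5)^3$ and $(z+5)^4$. The equation becomes

$$J:J-1:1=(z+4)^{11}:(z+5)^{11}:-1 .$$

*Klein's map therefore reduces to a Frobenius map, and his multiple factors arise by opening up points of multiplicity eleven.*

I shall go in the opposite direction. A rational curve transverse to $D$, reduced modulo a large prime $p$ and composed with Frobenius, has contact of order $p$ wherever it meets $D$. At each such point I make a substitution resembling Klein's,

$$(y-b)^{r}\,Q(y)^{m},\qquad r\ge m,$$

with $Q$ undetermined, and solve for the coefficients over $\mathbb Z_p$.

The use of Frobenius to enlarge a space of deformations goes back to Mori, and it is also used in the work on free curves just cited. For $X=\mathbb P^1$, Song, Wen and Zhang obtained all branch data of prime degree by lifting from characteristic $p$.⁶ In higher dimension the main task is to find a curve to start from.

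## §2. Positive curves

Let $g:\mathbb P^1\to X$ be defined over an algebraically closed field. I call $g$ *transverse* if $g^*D$ is a reduced divisor, and I write $N$ for the degree of that divisor. Each of its points $b$ maps to a smooth point of $D$. Let $m_b$ and $w_b$ be the numbers attached to the component through $g(b)$, and let $z_b$ be a local equation of this component. The differential $dz_b$ spans a line $\ell_b$ in the fibre at $b$ of

$$E=g^*\Omega_X .$$

For a subbundle $S\subset E$, consider its parabolic degree in the sense of Mehta and Seshadri,

$$\delta(S)=\deg S+\sum_{\ell_b\subset S}w_b. \tag{1}$$

*I call a transverse curve positive if $\delta(S)<0$ for every nonzero subbundle $S$, including $E$ itself.* In that case $\delta(S)\le-1/\mathsf m$, where $\mathsf m=\prod m_i$.

A subbundle with $\delta(S)\ge0$ has degree at least $-N$. In a family of transverse curves of finite type, such subbundles therefore lie in finitely many Quot schemes, and the incidences $\ell_b\subset S$ are closed conditions on subbundles. Chevalley's theorem shows that *positivity is a constructible condition*. This also holds for families over a finitely generated ring.

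Say that $S$ is *$\tau$-maximal* if it maximizes $\delta(S)-\tau\operatorname{rk}S$ among all subbundles, zero included. Such an $S$ exists, since the values of $\delta$ are discrete and bounded above. A homomorphism $\varphi:S_1(-1)\to E/S_2$ is *admissible* if it maps each $\ell_b$ contained in $S_1$ into the image of $\ell_b$ in $E/S_2$.

*If $S_1$ is $\tau$-maximal and $S_2$ is $(\tau-2)$-maximal, every admissible $\varphi$ is zero.*

Suppose that $\varphi$ has rank $\rho>0$. Let $S'(-1)$ be its kernel, and let $S''/S_2$ be the saturation of its image. Consider a point $b$ with $\ell_b\subset S_1$ and $\ell_b\not\subset S'$. If $\varphi$ kills $\ell_b$, the injection $(S_1/S')(-1)\to S''/S_2$ drops rank at $b$, which contributes at least $1>w_b$ to the degree of $S''/S_2$. Otherwise $\ell_b$ lies in $S''$ and not in $S_2$, which contributes $w_b$ to $\delta(S'')-\delta(S_2)$. Hence

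$$\delta(S'')-\delta(S_2)\ \ge\ \delta(S_1)-\delta(S')-\rho\ \ge\ (\tau-1)\rho .$$

The left side is at most $(\tau-2)\rho$, a contradiction.

Now compose any nonzero map $S_1(-1)\to S_1$ given by a linear form with the natural map $S_1\to E/S_2$. The result is admissible, so $S_1\subset S_2$. Thus *at most one subbundle is both $\tau$-maximal and $(\tau-2)$-maximal.*

## §3. Subsheaves of the cotangent sheaf

The numerical hypothesis enters through the following theorem of Campana and Păun.⁷

Let $Y$ be smooth and projective. Let $\Theta=\sum\theta_iT_i$ have simple normal crossing support and rational coefficients in $[0,1]$. On a Kawamata cover $\pi$ adapted to $\Theta$, the orbifold cotangent bundle $V$ is generated locally by $\pi^*\Omega_Y$ and the forms $z_i^{-\theta_i}dz_i$, where $z_i$ is an equation of $T_i$. Its first Chern class is $\pi^*(K_Y+\Theta)$. The theorem says: *if $K_Y+\Theta$ is pseudoeffective, then $c_1(\mathcal Q)\cdot\pi^*\alpha\ge0$ for every quotient $\mathcal Q$ of $V$ and every movable curve class $\alpha$ on $Y$.*

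Let $M$ be a smooth irreducible family of rational curves for which the evaluation $M\times\mathbb P^1\to X$ is smooth. Its geometric generic member $g$ is transverse, and it avoids every closed subset of $X$ of codimension at least two. In particular, a saturated subsheaf $\mathcal S\subset\Omega_X$ pulls back to a subbundle of $E$.

*There is an $\varepsilon>0$, depending only on $(X,\Delta)$, such that for all these $M$ and $\mathcal S$*

$$\delta(g^*\mathcal S)\le\frac{\varepsilon}{1+\varepsilon}\deg g^*\mathcal S. \tag{2}$$

By Kodaira's lemma, adding a suitable small effective divisor to $\Delta$ gives a klt pair with ample anticanonical class. Both properties survive the addition of $\varepsilon\Delta$ for small rational $\varepsilon>0$. After adding a general ample $\mathbb Q$-divisor, we have a klt pair $(X,\Theta_0)$ with

$$\Theta_0\ge(1+\varepsilon)\Delta,\qquad K_X+\Theta_0\sim_{\mathbb Q}0 .$$

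Take a log resolution $Y\to X$. Let $\Theta$ be the strict transform of $\Theta_0$ plus the reduced exceptional divisor. Then $K_Y+\Theta$ is $\mathbb Q$-linearly equivalent to an effective exceptional divisor. The curve $g$ lifts to $Y$ and misses the exceptional locus. Its class $\alpha$ is therefore movable, and $(K_Y+\Theta)\cdot\alpha=0$.

Let $I$ be the set of those $i$ for which $\mathcal S$ contains the conormal line of $D_i$ at the generic point of $D_i$. For $i\in I$, the sheaf $\mathcal S$ has a local section $dz_i+z_i\omega$ there, and $z_i^{-\theta_i}$ times this section lies in $V$. So saturating the pullback of $\mathcal S$ in $V$ increases its first Chern class by at least the pullback of $\sum_{i\in I}\theta_iD_i$. The theorem, applied to the quotient by this saturation, gives

$$\deg g^*\mathcal S+(1+\varepsilon)\sum_{i\in I}w_i\,(D_i\cdot g)\le0 .$$

For $i\notin I$, the points of $D_i$ at which the conormal line lies in $\mathcal S$ form a set of codimension at least two in $X$, which $g$ avoids. Hence $\delta(g^*\mathcal S)=\deg g^*\mathcal S+\sum_{i\in I}w_i(D_i\cdot g)$, and (2) follows.

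## §4. A family whose evaluation has irreducible fibres

By Zhang's theorem, our hypotheses imply that $X$ is rationally connected. Hence any finitely many points of $X$ lie on a very free rational curve, that is, one on which $T_X$ is ample.⁸

I shall use the standard deformation criterion three times.⁸ Let $C$ be a flat projective curve over a complete discrete valuation ring, and let $Z$ be a finite flat subscheme of its smooth locus, with a given morphism to $X$. Let $f_0$ be a morphism on the special fibre that agrees with the given one. *If $H^1(f_0^*T_X(-Z))=0$, the scheme of morphisms with the given restriction to $Z$ is smooth over the ring at $f_0$, with tangent space $H^0(f_0^*T_X(-Z))$.*

When the special fibre is a comb, a bundle on it has no $H^1$ provided two conditions hold: its restriction to the handle has no $H^1$, and neither does its restriction to any tooth, twisted by $\mathcal O(-1)$.

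*For every $A\ge1$ there is a smooth irreducible open subset $M\subset\operatorname{Hom}(\mathbb P^1,X)$ such that all summands of $g^*T_X$ have degree at least $A$ for $g\in M$, and such that the evaluation*

$$e:U=M\times\mathbb P^1\longrightarrow X$$

*is smooth with geometrically irreducible generic fibre.*

The construction is Kollár's.⁹ Put $K=\mathbb C(X)$, and regard the generic point $\eta$ as a $K$-point of $X$. Over some finite extension $K(\theta)$ there is a very free curve sending $0$ to $\eta$.

In $\mathbb P^1$ over $K[[\lambda]]$, blow up the closed point $\theta$ of the special fibre. The special fibre becomes a comb. Map its handle constantly to $\eta$, and map its teeth by the chosen curve and its conjugates. The criterion applies with $Z$ the section $\infty$, and gives a curve over $K((\lambda))$ sending $\infty$ to $\eta$. This curve is very free: after extending $K$, the vanishing of $H^1$ persists when we also subtract a section through one tooth.

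Compose this curve with $y\mapsto y^A$. Let $M$ be the connected component containing the result, in the smooth open subscheme of $\operatorname{Hom}(\mathbb P^1,X)$ where all summands have degree at least $A$. The map $e$ is smooth because each $g^*T_X$ is globally generated.

The generic fibre of evaluation at $\infty$ is a smooth irreducible $K$-variety with a point over $K((\lambda))$. As $K$ is algebraically closed in $K((\lambda))$, this fibre is geometrically irreducible. Since $M$ is stable under $\mathrm{PGL}_2$, the same holds for the generic fibre of $e$.

## §5. The general curve of the family is positive

Choose $A$ so that

$$\frac{\varepsilon A}{1+\varepsilon}\ge2n+1. \tag{3}$$

*Then the general member of $M$ is positive.* The proof is a parabolic form of the argument of Grauert and Mülich.¹⁰

By constructibility it suffices to treat the geometric generic member $g$. Suppose that it is not positive. The function

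$$\Phi(\tau)=\max_S\bigl(\delta(S)-\tau\operatorname{rk}S\bigr)$$

is convex and piecewise linear, with at most $n$ corners. By our supposition it is positive for $\tau<0$. It is linear on one of the $n+1$ intervals $[\tau-2,\tau]$ with $\tau=-1,-3,\dots,-(2n+1)$. A subbundle $S$ that is maximal at the midpoint of this interval is maximal at both ends. Since $\Phi(\tau)>0$,

$$S\ne0,\qquad \delta(S)>-(2n+1)\operatorname{rk}S. \tag{4}$$

By the uniqueness proved in §2, $S$ is defined over $\mathbb C(M)$. After shrinking $M$, it extends to a subbundle $\widetilde S\subset e^*\Omega_X$ on $U$.

Sections of $e^*\Omega_X$ can be differentiated along the fibres of $e$. This defines an $\mathcal O_U$-linear map

$$\psi:T_{U/X}\otimes\widetilde S\longrightarrow e^*\Omega_X/\widetilde S .$$

On the curve $g$, the bundle $T_{U/X}$ is the kernel of the surjection

$$\bigl(H^0(g^*T_X)\otimes\mathcal O\bigr)\oplus T_{\mathbb P^1}\longrightarrow g^*T_X .$$

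This map is also surjective on global sections. Its kernel therefore has no $H^1$, and is a sum of line bundles of degree at least $-1$. If $\psi$ were nonzero, some map $\mathcal O(-1)\to T_{U/X}$ would give a nonzero homomorphism $S(-1)\to E/S$.

Such a homomorphism is admissible. Indeed, suppose $\ell_b\subset S$. Near the generic point of the corresponding component of $e^{-1}(D)$, the bundle $\widetilde S$ has a section

$$e^*dz_b+(z_b\circ e)\,\omega .$$

Both $e^*dz_b$ and $z_b\circ e$ are constant along the fibres of $e$. The derivative of this section is thus divisible by $z_b\circ e$, so the homomorphism kills $\ell_b$. By §2, we conclude that $\psi=0$.

Now $\widetilde S$ defines a map from the generic fibre of $e$ to a Grassmannian of subspaces of $\Omega_{X,\eta}$, and $\psi$ is its differential. The fibre is geometrically irreducible and the characteristic is zero, so the map is constant. Hence $S=g^*\mathcal S$ for a saturated subsheaf $\mathcal S\subset\Omega_X$.

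All summands of $E$ have degree at most $-A$, so $\deg S\le-A\operatorname{rk}S$. By (2) and (3), $\delta(S)\le-(2n+1)\operatorname{rk}S$. This contradicts (4) and proves the assertion.

In particular, there is a dense open set $X^\circ\subset X\setminus D$ through each point of which passes a very free positive curve.

## §6. Positive curves through given points

*Any points $x_1,\dots,x_q$ outside $D$ lie on one positive curve.*

We may suppose that one of the points lies in $X^\circ$. Take a very free curve $h$ with $h(t_k)=x_k$, the $t_k$ being distinct. After composing with a cover of $\mathbb P^1$ of large degree, we may assume that $h^*T_X(-\sum t_k)$ is globally generated. The deformations of $h$ fixing the points $x_k$ then have smooth evaluation away from the $t_k$. So a general one is transverse, and we replace $h$ by it. Let $c$ be an upper bound for $\delta$ on the subbundles of $h^*\Omega_X$.

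Attach $l>c\,\mathsf m$ very free positive curves to $h$, at distinct points of $h^{-1}(X^\circ)$ other than the $t_k$. By the criterion of §4, this comb deforms over $\mathbb C[[\lambda]]$ to a map from $\mathbb P^1$ that still sends $t_k$ to $x_k$. The new curve is transverse, and its intersections with $D$ specialize bijectively to those of the comb.

Let $S$ be a subbundle of rank $\rho>0$ on the geometric generic fibre. After a finite base change, properness of the Quot scheme gives a flat limit of $E/S$ on the comb. Let $S_0$ be the kernel of this limiting quotient. On each component $\Gamma$ it generates a subbundle $S_\Gamma$ of rank $\rho$.

The cokernel of $S_0\to\bigoplus S_\Gamma$ has length at least $\rho$ at every node. It has length at least one at every point $b$ where the limiting quotient is not locally free. If there are $u$ such points $b$, a comparison of Euler characteristics gives

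$$\deg S\le\sum_\Gamma\deg S_\Gamma-u .$$

At the remaining points $b$, an incidence $\ell_b\subset S$ passes to the limit. Since every $w_b$ is less than one,

$$\delta(S)\le\sum_\Gamma\delta(S_\Gamma)\le c-\frac l{\mathsf m}<0 .$$

The geometric generic fibre is therefore positive. By constructibility there is a positive curve over $\mathbb C$ through the same points.

## §7. Composition with Frobenius

Fix a positive curve $g$ with $g(t_k)=x_k$. Choose the coordinate $y$ on $\mathbb P^1$ so that the points $t_k$ and $b$ are finite. We may also prescribe an integer $\kappa\ge1$ and jets

$$\gamma_k:\operatorname{Spec}\mathbb C[\sigma]/(\sigma^\kappa)\to X$$

centred at the $x_k$.

All these data are defined over a finitely generated ring $R\subset\mathbb C$. After enlarging $R$, we may assume the following:

- $X$ is smooth and projective over $R$, and the $D_i$ are relative Cartier divisors.
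- $g^*D$ is the sum of the sections $b$, and the differences between the points $b$ and $t_k$ are all units.
- Every geometric fibre of $g$ is positive. This is possible by §2.

By Cassels's embedding theorem, $R$ embeds in $\mathbb Z_p$ for infinitely many primes $p$.¹¹ Fix such an embedding with $p$ large. Let $\bar g$ be the reduction of $g$, let $F$ be the map $y\mapsto y^p$, and put

$$f_0=\bar g\circ F .$$

The reductions of the points $b$ and $t_k$ lie in $\mathbb F_p$, so $F$ fixes them. Write $y_b=y-b$, and define

$$h_b=\Bigl\lfloor\frac p{m_b}\Bigr\rfloor-1,\qquad r_b=p-m_bh_b,\qquad v_b=p-h_b .$$

Then

$$m_b\le r_b<2m_b,\qquad v_b\le pw_b+2. \tag{5}$$

Let $T'\subset f_0^*T_X$ be the subsheaf of those sections $\xi$ for which $dz_b(\xi)$ vanishes to order at least $v_b$ at every $b$.

*The least degree of a summand of $T'$ tends to infinity with $p$.*

The proof uses the canonical connection, as in the estimates of Shepherd-Barron and Sun for the instability of Frobenius pullbacks.¹² We work over $\overline{\mathbb F}_p$, with $E=\bar g^*\Omega_X$. Near $b$, complete $\omega_1=dz_b$ to a frame $\omega_1,\dots,\omega_n$ of $E$. The dual $E'$ of $T'$ contains $F^*E$ and has the local frame

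$$y_b^{-v_b}\omega_1,\ \omega_2,\ \dots,\ \omega_n .$$

The $\omega_i$ are horizontal for the canonical connection $\nabla$ of $F^*E$. Hence $\nabla$ has at most logarithmic poles on $E'$, at the $N$ points $b$.

Write $E'=\bigoplus\mathcal O(d_i)$ with $d_1\ge\dots\ge d_n$. Let $\rho$ be the first index with $d_\rho-d_{\rho+1}>N$, or $\rho=n$ if there is none. Let $S'$ be the sum of the first $\rho$ summands. The linear map

$$S'\longrightarrow(E'/S')\otimes\Omega_{\mathbb P^1}\Bigl(\sum b\Bigr)$$

induced by $\nabla$ vanishes for reasons of degree. By Cartier descent over the function field, $S'$ is the saturation in $E'$ of $F^*S$ for a subbundle $S\subset E$.

The quotient $S'/F^*S$ embeds in $E'/F^*E$, so its length at $b$ is at most $v_b$. If $\ell_b\not\subset S$, this length is zero, since we may then choose a frame of $S$ among $\omega_2,\dots,\omega_n$. By (5) and the positivity of $\bar g$,

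$$\rho\bigl(d_1-(n-1)N\bigr)\le\deg S'\le p\,\delta(S)+2N\le-\frac p{\mathsf m}+2N .$$

Thus $d_1\to-\infty$, as asserted.

Let $Z\subset\mathbb P^1_{\mathbb Z_p}$ be the union of the subschemes $(y-t_k)^\kappa=0$. Its degree does not depend on $p$. We may therefore take $p$ so large that $p\ge\kappa$, that $p>2m_i$ for all $i$, and that

$$H^1\bigl(T'(-Z)\bigr)=0. \tag{6}$$

## §8. Determination of the coefficients

Map $Z$ to $X$ by the jets $\gamma_k\bigl(p(y-t_k)\bigr)$. Modulo $p$ these jets are constant. So is $f_0$ on each part of $Z$, because $p\ge\kappa$, and the two maps agree.

Since $f_0^*T_X/T'$ is a torsion sheaf, (6) gives $H^1(f_0^*T_X(-Z))=0$. By §4, the scheme of morphisms with the given restriction to $Z$ has completed local ring $\mathbb Z_p[[u]]$ at $f_0$. Here $u$ is a system of coordinates on $H^0(f_0^*T_X(-Z))$.

Let $f$ be the universal morphism over this ring. The series $z_b\circ f_0$ is $y_b^{\,p}$ times a unit $\epsilon_b$. The Weierstrass preparation theorem therefore writes $z_b\circ f$ as a unit times a polynomial

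$$P_b=y_b^{\,p}+c_{b,1}\,y_b^{\,p-1}+\dots+c_{b,p},$$

whose coefficients $c_{b,\nu}(u)$ lie in the maximal ideal $(p,u)$.

In the direction of a tangent vector $\xi$, the first variation of $P_b$ is $\epsilon_b^{-1}dz_b(\xi)$ modulo $y_b^{\,p}$. The coefficients $c_{b,\nu}$ with $\nu>h_b$ record this variation modulo $y_b^{\,v_b}$. By (6), the map

$$H^0\bigl(f_0^*T_X(-Z)\bigr)\longrightarrow\bigoplus_b\mathcal O/(y_b^{\,v_b}),\qquad \xi\longmapsto\bigl(dz_b(\xi)\bigr)_b$$

is surjective. Hence *the linear parts of the $c_{b,\nu}$ with $\nu>h_b$, taken for all $b$ together, are independent modulo $p$.*

Now introduce polynomials with undetermined coefficients,

$$Q_b=y_b^{\,h_b}+q_{b,1}\,y_b^{\,h_b-1}+\dots+q_{b,h_b},$$

and require

$$P_b=y_b^{\,r_b}\,Q_b^{\,m_b}\qquad\text{for every }b. \tag{7}$$

Comparing coefficients gives $p$ equations for each $b$ in the unknowns $u$ and $q$. They hold modulo $p$ at the origin. Their linear parts are those of

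$$c_{b,\nu}-m_b\,q_{b,\nu}\quad(\nu\le h_b),\qquad\qquad c_{b,\nu}\quad(\nu>h_b).$$

These are independent modulo $p$. Those of the second kind are independent by what was just shown, and each one of the first kind contains its own variable $q_{b,\nu}$ with a unit coefficient. Hensel's lemma gives a solution of (7) with all unknowns in $p\mathbb Z_p$.

This solution is a morphism $f:\mathbb P^1_{\mathbb Z_p}\to X$ lifting $f_0$. The divisor $f^*D$ is finite and flat over $\mathbb Z_p$, and its special fibre is supported at the points $b$. It is therefore the union of the disjoint schemes $P_b=0$, and the scheme $P_b=0$ comes from the single component of $D$ through $\bar g(b)$. By (5) and (7), every root of $P_b$ has multiplicity at least $m_b$.

Finally, the inclusion of the countable field $\operatorname{Frac}R$ in $\mathbb C$ extends to an embedding of $\mathbb Q_p$ in $\mathbb C$. *Under this embedding $f$ becomes an orbifold curve on $X$ through $x_1,\dots,x_q$.* This proves the theorem stated at the outset.

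## §9. Summary of the results

Let $X$ be smooth and projective, let $(X,\Delta)$ be klt, and let $-(K_X+\Delta)$ be nef and big.

1) *Any finitely many points outside $D$ lie on one orbifold curve. A finite jet may be prescribed at each point, up to a rescaling of the local parameter.*

2) *The curve can be chosen in the class $p\,[g]$ for infinitely many primes $p$, where $g$ is a fixed positive curve through the points. It meets $D$ only at smooth points of $D$. Its order of contact with $D_i$ is divisible by $m_i$ except at no more than $D_i\cdot g$ points, a number independent of $p$.*

3) *Campana's conjecture holds: every Fano orbifold with finite multiplicities is rationally connected by orbifold curves.* Indeed, orbifold curves form countably many families of finite type, so by 1) the pairs of points joined by one of these families are dense in $X\times X$.

## §10. Two consequences, and what remains open

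Take for $X$ the hyperplane $\sum x_i=0$ in $\mathbb P^{n+1}$, with its $n+2$ coordinate divisors. The Fano condition reads $\sum1/m_i>1$. We obtain an analogue of Klein's three-term identity with any number of terms:

*If $\sum_{i=0}^{n+1}1/m_i>1$, there are pairwise coprime binary forms $F_0,\dots,F_{n+1}$ of equal positive degree, with sum zero and no other linear relation, such that every root of $F_i$ has multiplicity at least $m_i$. The curves which these forms define pass through any prescribed finite set of points off the coordinate divisors.*

This includes Campana's example of four lines in the plane with multiplicities $2,3,7,41$.

Next, under our hypotheses the pseudoeffective cone of $X$ is spanned by finitely many prime divisors.¹³ In §6, let the first curve $h$ also pass through a point of each of these divisors and through a point on none of them. Release these extra points when deforming $h$. The classes of $h$, $g$ and $f$ are then positive on every one of the divisors. Thus *the orbifold curves can be taken with class in the interior of the cone of movable curves*. This is the stronger property under which Chen, Lehmann and Tanimoto prove weak approximation at places of good reduction.³

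Campana also considered a divisible form of the question, in which every order of contact with $D_i$ must be a multiple of $m_i$. That form is related to the theorem of Keel and McKernan on the smooth loci of log del Pezzo surfaces.¹⁴ It is not proved here, because the factors $y_b^{\,r_b}$ in (7) leave finitely many exceptional contacts. Nor does the argument cover infinite multiplicities.

---

¹ F. Campana, *Orbifoldes géométriques spéciales et classification biméromorphe des variétés kählériennes compactes*, J. Inst. Math. Jussieu 10 (2011).

² F. Campana, *Connexité rationnelle des variétés de Fano*, Ann. Sci. ÉNS 25 (1992). J. Kollár, Y. Miyaoka and S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).

³ Q. Chen, B. Lehmann and S. Tanimoto, *Campana rational connectedness and weak approximation*, preprint (2024).

⁴ E. Jovanovic, B. Lehmann and E. Riedl, *Free curves and fundamental groups*, preprint (2025).

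⁵ F. Klein, *On the eleventh degree transformation of elliptic functions*, Math. Ann. 15 (1879), §8; translated by Y. Stone, arXiv:2105.08602.

⁶ S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. 110 (1979). J. Song, H. Wen and Z. Zhang, *The Hurwitz existence problem in prime degree*, arXiv:2609.20572.

⁷ F. Campana and M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019), Theorem 1.3.

⁸ Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. reine angew. Math. 590 (2006). J. Kollár, *Rational Curves on Algebraic Varieties*, Springer (1996), IV.3.9 for very free curves and II.1 for deformations.

⁹ J. Kollár, *Rationally connected varieties over local fields*, Ann. of Math. 150 (1999).

¹⁰ For ordinary bundles on free rational curves, compare B. Lehmann and E. Riedl, *Restricted tangent bundles for general free rational curves*, IMRN (2023).

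¹¹ J. W. S. Cassels, *An embedding theorem for fields*, Bull. Austral. Math. Soc. 14 (1976). A finitely generated field of characteristic zero embeds in $\mathbb Q_p$ for infinitely many $p$, with any given finite set of nonzero elements going to units.

¹² N. Shepherd-Barron, *Semi-stability and reduction mod p*, Topology 37 (1998). X. Sun, *Remarks on semistability of G-bundles in positive characteristic*, Compositio Math. 119 (1999).

¹³ C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010), Corollary 1.3.2.

¹⁴ S. Keel and J. McKernan, *Rational curves on quasi-projective surfaces*, Mem. Amer. Math. Soc. 669 (1999).
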